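\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cC{\mathcal C}\def\fn{\mathfrak n}
\def\lc{\lesssim}\def\gc{\gtrsim}\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\pf{\noindent{\bf Proof.} }

\begin{document}
\title{Lebesgue constants of convex sets in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine, up to absolute constants, the Lebesgue constant of the Fourier partial sum over a planar convex set. Nothing is assumed about smoothness, curvature, or the position of the set relative to the lattice.
\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\R^2$ be a bounded convex set, open or closed. Write $e(t)=e^{2\pi it}$ and
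$$D_K(x)=\sum_{n\in K\cap\Z^2}e(n\cdot x),\qquad L(K)=\int_{\T^2}|D_K(x)|\,dx .$$
The Lebesgue constant $L(K)$ is the norm, on $C(\T^2)$ or $L^1(\T^2)$, of the partial sum operator with frequencies in $K$. It is a classical problem to find its order of magnitude, in particular for the dilates $K=R\Omega$ of a fixed convex body.

The order is $\log^2R$ for polygons (Belinskii \cite{Be}). It is $R^{1/2}$ for the disc (Il'in, Babenko \cite{Ba}) and for smooth curved bodies. For general $\Omega$ one knows that $L(R\Omega)$ lies between these two rates, the upper bound being due to Yudin \cite{Y}, and Podkorytov \cite{P1} constructed bodies with intermediate growth. Uniform bounds for polygons are in \cite{YY}, \cite{KL}, and \cite{Li} surveys the subject. To our knowledge the order of $L(K)$ for a general convex set has not been determined, even up to a power of $R$.

We solve this problem in the plane. Let $h(\xi)=\sup_{y\in K}y\cdot\xi$, and define the caps and their areas by
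$$\cC(\xi,T)=\{y\in K:y\cdot\xi\ge h(\xi)-T\},\qquad \mu(\xi)=\mu_K(\xi)=|\cC(\xi,1)| .$$

\begin{thm}\label{main}
Suppose that $K$ contains a disc of radius $2$. Then\footnote{$A\lc B$ means $A\le CB$, and $A\approx B$ means $A\lc B\lc A$. These constants, and those called $c$ and $C$, are absolute unless a subscript indicates otherwise.}
\begin{equation}\label{formula}
L(K)\approx\int_{\T^2}S(x)\,dx,\qquad S(x)=\Big(\sum_{k\in\Z^2}\mu_K(x+k)^2\Big)^{1/2}.
\end{equation}
\end{thm}

A homothety about a support point shows that
\begin{equation}\label{doubling}
|\cC(\xi,T)|\le T^2\mu_K(\xi),\qquad \mu_K\le\mu_{TK}\le T^2\mu_K\qquad(T\ge1).
\end{equation}
Since $\mu_K$ is not changed by translating $K$, we obtain the following.

\begin{cor}
For $K$ as above, $\tau\in\R^2$ and $T\ge1$,
$$L(K+\tau)\approx L(K),\qquad L(K)\lc L(TK)\lc T^2L(K).$$
\end{cor}

Rotations behave differently, because the periodization in \eqref{formula} carries arithmetic information.

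\begin{thm}\label{examples}
{\rm(i)} If $K$ is an ellipse with semiaxes $a\ge b\ge2$ parallel to the coordinate axes, then $L(K)\approx b^{1/2}\log(2a/b)$.

{\rm(ii)} There are a convex body $\Omega$ and a rotated copy $\Omega'$ such that, for large $R$, $L(R\Omega)\lc R^{1/4}\log^2R$ and $L(R\Omega')\gc R^{2/7}$.
\end{thm}

\noindent{\it Remark.} One inequality in \eqref{formula} is easy on average. The cap estimate
\begin{equation}\label{pod}
|\widehat{1_K}(\xi)|\lc\mu(\xi)+\mu(-\xi)
\end{equation}
holds for all planar convex sets (Podkorytov \cite{P2}; {\it cf.} \cite{BNW}). By Parseval's identity, as in Kendall \cite{Ke}, the mean of $|D_{K+\tau}(-x)|^2$ over $\tau\in[0,1]^2$ is $\sum_k|\widehat{1_K}(x+k)|^2$. Hence
\begin{equation}\label{kendall}
\int_{[0,1]^2}L(K+\tau)\,d\tau\lc\int_{\T^2}S .
\end{equation}
The main difficulty is the lower bound, where cancellation between the terms of the Poisson sum must be excluded. Where one term dominates we use subharmonicity. Many comparable terms can pile up along closed geodesics of the torus, and there we use a fourth moment.

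\medskip
{\it Structure of the paper:} In \S2 we cut $K$ into cells. In \S3 we define an auxiliary quantity $\Lambda$, state three propositions about it, and deduce Theorem \ref{main}. The upper bounds are proved in \S4, and the lower bounds in \S5--\S7. Theorem \ref{examples} is proved in \S8.

\section{A decomposition into cells}

A closed set contains the same lattice points as a slight open dilate. By \eqref{doubling} we may therefore assume until \S8 that $K$ is open. We write $D=D_K$.

For $y\in K$ let $M(y)=(K-y)\cap(y-K)$ be the centred Macbeath region ({\it cf.} \cite{BL}), and let $v(y)$ be its area. Let $\|\cdot\|_y$ be the norm with unit ball $M(y)$, and $\|\cdot\|_y^*$ the dual norm, with unit ball $M^*(y)$. By convexity
\begin{equation}\label{slow}
(1-s)M(y)\subset M(y+z)\subset(1+s)M(y)\quad\text{if }z\in sM(y),\ 0<s<1 .
\end{equation}
The letter $u$ denotes a primitive vector of $\Z^2$, taken up to sign, and $u^\perp$ is its rotation by $\pi/2$. Put $d_u(y)=1/\|u\|_y$. This is the distance, in units of $u$, from $y$ to the nearer end of the chord through $y$ parallel to $u$. Clearly
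\begin{equation}\label{height}
2d_u(y)\|u^\perp\|_y^*\le v(y)\le4d_u(y)\|u^\perp\|_y^* .
\end{equation}

We match points with frequencies by the map underlying the entropic barrier \cite{BE}. Let $Y(\xi)$ be the mean of the probability density proportional to $e^{y\cdot\xi}1_K(y)$. Its derivative $Y'(\xi)$ is the covariance matrix, and it is standard that $Y:\R^2\to K$ is a diffeomorphism.

\begin{lem}\label{geom}
Let $y=Y(\xi)$ and $T\ge1$. Then
\begin{gather*}
y+M(y)\subset\cC(\xi,C),\qquad \cC(\xi,T)\subset y+CTM(y),\qquad\|\xi\|_y^*\lc1,\\
\mu(\xi)\approx v(y)\approx(\det Y'(\xi))^{1/2},\qquad\|Y'(\xi)\zeta\|_y\approx\|\zeta\|_y^* .
\end{gather*}
\end{lem}

\pf A log-concave probability density $q$ on $\R^2$ with mean zero and identity covariance satisfies $q(z)\approx1$ for $|z|\le c$ (\cite{LV}, Theorem 5.14). If $q(z)\ge q(0)/2$, then $q\gc1$ on the convex hull of $z$ and this disc, so $|z|\lc1$. Log-concavity now gives $q(z)\le Ce^{-c|z|}q(0)$.

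Put $|z|_\xi=|Y'(\xi)^{-1/2}z|$. We conclude that $|z|_\xi\le c$ implies $z\in M(y)$, and that
$$z\cdot\xi\le C-c|z|_\xi\quad\text{whenever }y+z\in K .$$
Applied to $\pm z\in M(y)$ this gives $|z|_\xi+|z\cdot\xi|\lc1$. Thus $|\cdot|_\xi\approx\|\cdot\|_y$. The same inequality gives $h(\xi)-y\cdot\xi\le C$ and both inclusions. Finally $\mu\approx v$ by \eqref{doubling}.\qed

\medskip
Choose a maximal family of points $y_\nu$ for which the sets $y_\nu+\frac1{80}M(y_\nu)$ are disjoint. We write $M_\nu$, $M_\nu^*$, $v_\nu$, $\|\cdot\|_\nu$ for the objects at $y_\nu$. By \eqref{slow} the sets $y_\nu+\frac1{20}M_\nu$ cover $K$, and the {\it cells} $Q_\nu=y_\nu+\frac1{10}M_\nu$ have bounded overlap. The usual Whitney construction gives $0\le\phi_\nu\in C_c^\infty(Q_\nu)$ with
\begin{equation}\label{partition}
\sum_\nu\phi_\nu=1_K,\qquad|\partial_{z_1}\cdots\partial_{z_l}\phi_\nu|\le C_l\|z_1\|_\nu\cdots\|z_l\|_\nu .
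\end{equation}

Let $\xi_\nu=Y^{-1}(y_\nu)$. By Lemma \ref{geom} and \eqref{slow} there is an absolute $r>0$ with
\begin{equation}\label{r}
Y(\xi_\nu+2rM_\nu^*)\subset Q_\nu .
\end{equation}
The {\it dual cells} $E_\nu=\xi_\nu+rM_\nu^*$ therefore have bounded overlap. Moreover
\begin{equation}\label{dual}
E_\nu\subset CM_\nu^*,\qquad|E_\nu|\approx|Y^{-1}(Q_\nu)|\approx1/v_\nu .
\end{equation}

Fix a large power of two $C_0$. A cell is {\it fat} if $\|k\|_\nu^*\ge C_0$ for all $k\in\Z^2\setminus\{0\}$. By the transference theorem of the geometry of numbers, $\Z^2$ then has covering radius $O(1/C_0)\le1/2$ in the norm $\|\cdot\|_\nu$. So for $T\ge1$ every translate of $TM_\nu$ contains $\approx T^2v_\nu$ lattice points.

\section{Reduction to three propositions}

From now on $V$ and $m$ are integer powers of two, and $m\ge m_0$, where $m_0$ is a fixed power of two much larger than $C_0$. Put $C_1=8C_0$ and $V_*=4C_0m_0$. The cell $Q_\nu$ has {\it level} $V$ if $V\le v_\nu<2V$.

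Given $u,m,V$ put $W=V/m$. The intervals $[bW,(b+1)W)$, $b\in\Z$, are called {\it blocks}. Let
$$Z(u,m,V)=\{u^\perp\cdot y:\ y\in K,\ d_u(y)\ge m/2,\ v(y)\le4V\}.$$
Let $V(u,m)$ be the largest $V$ for which $Z(u,m,V)$ meets at least $W/C_1$ blocks, with $V(u,m)=0$ if there is none.

To see that a largest one exists, let $w\ge4$ be the length of $u^\perp\cdot K$. Every such $V$ satisfies $W/C_1\le w/W+2$ and $mw\le2|K|$, so $V\lc|K|$. Also, since $Z$ increases with $V$, either $V(u,m)=0$ or $V(u,m)\ge C_1m$.

For $P\subset\R^2$ let $\fn(P)$ be the largest number of lattice points in a translate of $P$, so that $|P|\le\fn(P)$. If $V>V(u,m)$, then $Z(u,m,V)$ meets fewer than $W/C_1$ blocks, and it is empty unless $W>1$. Hence
\begin{equation}\label{count}
\fn\big(\{y\in K:d_u(y)\le4m,\ \dist(u^\perp\cdot y,Z(u,m,V))\le CW\}\big)\lc V^2/m .
\end{equation}
Indeed $O(W^2)$ lattice lines parallel to $u$ are involved, each with $O(m)$ points.

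A cell $Q_\nu$ of level $V$ is {\it absorbed} by $(u,m)$ if $m\le d_u(y_\nu)<2m$ and $V\le V(u,m)$. It is {\it free} if no pair absorbs it.

{\it Free cells of level $V\ge V_*$ are fat.} Otherwise $\|u^\perp\|_\nu^*<C_0$ for some $u$, and $V\le4C_0d_u(y_\nu)$ by \eqref{height}. The corresponding $m$ satisfies $m\ge m_0$ and $W\le C_1$. Since $Z(u,m,V)$ is not empty, $(u,m)$ absorbs the cell.

Define
$$\Pi(V)=\Pi_1(V)+\Pi_2(V)=\frac{\#\{\text{free cells of level }V\}}{V}+\sum_{(u,m):\,V(u,m)\ge V}\frac1m .$$
This vanishes for large $V$. Let $V_0\ge V_*$ be least such that $\Pi(V)<1/m_0$ for all $V\ge V_0$, and put
$$\Lambda=V_0+\sum_{V\ge V_0}V\,\Pi(V).$$
If $K$ and its cells are moved by a translation or by an element of $GL_2(\Z)$, then $\Lambda$ does not change. We shall also need the semidiscrete kernel
$$D^\flat(t,\theta)=\sum_{j\in\Z}e(j\theta)\int1_K(s,j)e(st)\,ds .$$

\begin{prop}\label{upper}
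We have $L(K)\lc\Lambda$ and $\int_{\T^2}S\lc\Lambda$. Moreover
\begin{equation}\label{alias}
\int_0^1|D(t,\theta)-D^\flat(t,\theta)|\,d\theta\lc\Lambda\qquad(|t|\le1/2).
\end{equation}
\end{prop}

\begin{prop}\label{cells}
If $V\ge V_*$, then
$$\min(1,\Pi_1(V))\lc\int_{\T^2}\big(\log^+(C|D|/V)\big)^2 .$$
\end{prop}

\begin{prop}\label{strips}
Let $0<\eps<1$ and suppose that $V=V(u,m)\ge\eps\Lambda$. Let $T_{u,m}=\{x\in\T^2:\dist(u\cdot x,\Z)\le C/m\}$. Then
$$\int_{T_{u,m}}\big(\log^+(C_\eps|D|/V)\big)^2\gc_\eps1/m .$$
\end{prop}

\noindent{\bf The propositions imply Theorem \ref{main}.}
Let $G_V=\log^+(C_\eps|D|/V)$ and $V\ge\max(V_*,\eps\Lambda)$. For each $u$ occurring in $\Pi_2(V)$ let $m_u$ be the least corresponding $m$. Choose finitely many $u$ such that $\sigma=\sum1/m_u\approx\min(1,\Pi_2(V))$.

The strips $T_{u,m_u}$ are pairwise independent events, so the sum of their indicators has squared $L^2$ norm $O(\sigma)$. Since $G_V$ decreases in $V$, Proposition \ref{strips} and Cauchy--Schwarz give $\sigma\lc_\eps\int G_V^4$. With Proposition \ref{cells} we obtain
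$$\min(1,\Pi(V))\lc_\eps\int_{\T^2}(G_V^2+G_V^4).$$
Now $\sum_VV(G_V^2+G_V^4)\lc_\eps|D|$ pointwise. Also either $V_0=V_*$ or $\Pi(V_0/2)\ge1/m_0$. Therefore
$$\Lambda\le C+C\sum_{V\ge V_*}V\min(1,\Pi(V))\le C+2C\eps\Lambda+C_\eps' L(K).$$
Fix a small $\eps$. Since $L(K)\ge1$, we get $\Lambda\lc L(K)$.

The same bound holds for every translate of $K$, so \eqref{kendall} gives $\Lambda\lc\int S$. Proposition \ref{upper} supplies the two reverse inequalities.\qed

\section{Upper bounds -- the proof of Proposition \ref{upper}}

We sort the cells into groups of three types, and give each group a cost.

\smallskip
(I) A single free cell of level at least $V_0$. The cost is $1$.

(II) The cells absorbed by a pair $(u,m)$ with $V(u,m)\ge V_0$. A cell absorbed by several such pairs is assigned to one of them. The cost is $V(u,m)/m$.

(III) All remaining cells. They have level less than $V_0$. The cost is $V_0$.
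\smallskip

The total cost is at most $\Lambda$. For a given group let $P$ be the union of its cells and $\phi$ the sum of its functions $\phi_\nu$. For type II, \eqref{count} at level $2V(u,m)$ gives $\fn(P)\lc V(u,m)^2/m$.

\begin{lem}
For the group of type {\rm III}, $\fn(P)\lc V_0^2$.
\end{lem}

\pf If $v(Y(0))\le\frac32V_0$, then $\fn(K)\lc|K|=\mu(0)\lc V_0$. Assume otherwise, and let $y$ lie in a cell $Q_{\nu'}$ of the group. Then $v(y)<\frac32V_0$, so some $\xi$ on the segment from $0$ to $Y^{-1}(y)$ has $v(Y(\xi))=\frac32V_0$. A cell $Q_\nu$ containing $Y(\xi)$ has level $V_0$, by \eqref{slow}. Lemma \ref{geom} gives
$$y\in\cC(\xi,C)\subset y_\nu+C'M_\nu .$$
At most $V_0$ cells of level $V_0$ are free. They are fat, so they contribute $O(V_0^2)$ to $\fn(P)$.

Suppose instead that $Q_\nu$ is absorbed by a pair with direction $u$. Let $m_u$ be the least $m$ with $V(u,m)\ge V_0$. Then $d_u(y_\nu)\ge m_u$, and $m_u\ge2m_0$ because $\Pi(V_0)<1/m_0$. There are two cases.

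If $d_u(y_{\nu'})<m_u$, then by \eqref{height} $u^\perp\cdot y$ lies within $O(V_0/m_u)$ of the point $u^\perp\cdot y_\nu$ of $Z(u,m_u/2,V_0)$. So $y$ belongs to the set in \eqref{count} for $(u,m_u/2,V_0)$.

Otherwise $m\le d_u(y_{\nu'})<2m$ for some $m\ge m_u$. Then $V(u,m)<V_0$, since $Q_{\nu'}$ is not in a group of type II. So $y$ belongs to the set in \eqref{count} for $(u,m,V_0)$.

Thus each $u$ contributes $O(V_0^2/m_u)$, and $\sum_u1/m_u\le\Pi(V_0)\le1$.\qed

\medskip
\noindent{\bf The bound for $L(K)$.} We estimate the $L^1$ norm of $F(x)=\sum_n\phi(n)e(n\cdot x)$ by the cost. For type I use Poisson summation and
\begin{equation}\label{decay}
|\widehat{\phi_\nu}(\zeta)|\lc v_\nu(1+\|\zeta\|_\nu^*)^{-4}.
\end{equation}
For type III use $\|F\|_2^2\le\fn(P)$. For type II write
\begin{equation}\label{diff}
m(\phi(\cdot+u)-\phi)=\int_0^1\tilde\phi(\cdot+su)\,ds,\qquad\tilde\phi=m\,\partial_u\phi .
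\end{equation}
By \eqref{partition}, $\tilde\phi$ is bounded and vanishes off $P$. With $\omega(x)=1+m^2|1-e(u\cdot x)|^2$ we get $\int|F|^2\omega\lc\fn(P)$. Since $\int\omega^{-1}\lc1/m$, it follows that $\|F\|_1\lc V(u,m)/m$.

\medskip
\noindent{\bf The bound for $S$.} Split the sum defining $S$ according to which set $Y^{-1}(P)$ contains $x+k$. For type I use $\int_{Y^{-1}(P)}\mu\lc1$. For the other types use Cauchy--Schwarz and $\int_{Y^{-1}(P)}\mu^2\approx|P|\le\fn(P)$, which follows from Lemma \ref{geom}. For type II we gain the required factor $m^{-1/2}$, because $|u\cdot\xi|\lc\|u\|_{Y(\xi)}\lc1/m$ on $Y^{-1}(P)$.

\medskip
\noindent{\bf Proof of \eqref{alias}.} Let $u_0=(1,0)$, fix $t$, and put
$$A\phi(\theta)=\sum_ja_je(j\theta),\qquad a_j=\sum_{s\in\Z}\phi(s,j)e(st)-\int\phi(s,j)e(st)\,ds .$$
Again it suffices to bound $\|A\phi\|_1$ by the cost. For type I let $d=d_{u_0}(y_\nu)$. Poisson summation, \eqref{decay} and \eqref{height} give
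$$\|A\phi\|_1\lc\sum_{k\ne0}d\,(1+d|t+k|)^{-2}\lc1 .$$

For the other types note that $|\partial_s^l\phi|\lc d_{u_0}^{-l}$ for $l\le2$. On each row cut off smoothly the part within distance $2$ of the ends. That part contributes $O(1)$ to $a_j$. The rest has second derivative $O(1)$ in $L^1$, and contributes $O(1)$ by Poisson summation. Hence $|a_j|\lc1$ and
$$\|A\phi\|_2^2\lc\sum_j|a_j|\lc\fn(P).$$
This settles type III. For type II with $u=\pm u_0$, only $O((V(u,m)/m)^2)$ rows meet $P$, and $|a_j|\lc1$ suffices.

For type II with $u\ne\pm u_0$, the same $L^2$ bound holds for all translates of $\tilde\phi$. Translating $\phi$ by $u$ multiplies $A\phi$ by $e(-u\cdot(t,\theta))$. So \eqref{diff} gives $\int|A\phi|^2\omega(t,\theta)\,d\theta\lc\fn(P)$. The second coordinate of $u$ is a nonzero integer, hence $\int\omega(t,\theta)^{-1}d\theta\lc1/m$. Cauchy--Schwarz finishes the proof.\qed

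\section{Lower bounds on dual cells -- the proof of Proposition \ref{cells}}

The next lemma takes the place of an asymptotic expansion of $\widehat{1_K}$. It needs no information about the other terms of the Poisson sum.

\begin{lem}\label{jensen}
If $Q_\nu$ is fat, then $\int_{E_\nu}\log^+(C|D|/v_\nu)\gc1/v_\nu$.
\end{lem}

\pf Let $\eta>0$ be a small absolute constant and $\zeta\in\eta M_\nu^*$. Put $t_n=h(\xi_\nu)-n\cdot\xi_\nu\ge0$, and consider the entire function
$$F(s)=v_\nu^{-1}\sum_{n\in K\cap\Z^2}e\big(st_n-(n-y_\nu)\cdot\zeta\big).$$
For real $s$ we have $|F(s)|=|D(\zeta+s\xi_\nu)|/v_\nu$.

By Lemma \ref{geom}, $\|n-y_\nu\|_\nu\lc1+t_n$. By fatness there are $O(T^2v_\nu)$ points with $t_n\le T$, for $T\ge1$, and $\gc v_\nu$ points with $t_n\le C$. It follows that
$$|F(s)|\lc(\operatorname{Im}s)^{-2}\quad(0<\operatorname{Im}s\le2),\qquad|F(i)|\ge c-C\eta\gc1 .$$

Let $\varpi$ be harmonic measure at $i$ for the trapezoid with vertices $1\pm\eta$ and $\pm3+2i$. The trapezoid is convex, so $\varpi$ has bounded density with respect to arclength. Its base $J=[1-\eta,1+\eta]$ has $\varpi(J)\gc1$, and $\log(1/\operatorname{Im}s)$ is integrable over the other sides. Subharmonicity of $\log|F|$ gives $\int_J\log|F|\,d\varpi\ge-C$. Hence $\int_J\log^+(C'|F|)\,ds\gc1$ for a large $C'$.

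Finally integrate in $\zeta$, noting that $\zeta+s\xi_\nu\in E_\nu$ for $s\in J$.\qed

\medskip
Let $\chi_\nu(x)=\sum_k1_{E_\nu}(x+k)$. Consider a finite family of fat cells with $v_\nu\ge V'$, and let $E\subset\T^2$ be the image of the union of their dual cells. Lemma \ref{jensen} and Cauchy--Schwarz show that
\begin{equation}\label{cs}
\Big\|\sum\chi_\nu\Big\|_2^2\lc\sum\frac1{v_\nu}\quad\Longrightarrow\quad\int_E\big(\log^+(C|D|/V')\big)^2\gc\sum\frac1{v_\nu}.
\end{equation}
The $E_\nu$ have bounded overlap in $\R^2$. To verify the hypothesis we therefore need only sum
$$O_{\nu\nu'}=\sum_{k\ne0}|E_\nu\cap(E_{\nu'}+k)| .$$
By \eqref{dual}, only those $k$ in $\Gamma=C(M_\nu^*+M_{\nu'}^*)$ contribute.

\begin{lem}\label{overlap}
Either $O_{\nu\nu'}\lc(v_\nu v_{\nu'})^{-1}$, or there is $u$ with $u^\perp\in\Gamma\cap\Z^2\subset\Z u^\perp$ and
$$O_{\nu\nu'}\lc(v_\nu v_{\nu'})^{-1}\min(d_u(y_\nu),d_u(y_{\nu'})).$$
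\end{lem}

\pf For symmetric convex sets $A,B$ we have $1_{2A}*1_{2B}\ge|A\cap B|$ on $A+B$. So each term is $\lc|M_\nu^*\cap M_{\nu'}^*|\lc(v_\nu v_{\nu'}|\Gamma|)^{-1}$.

If $\Gamma\cap\Z^2$ spans the plane, it has $O(|\Gamma|)$ elements. If it is $\{0\}$, there is nothing to prove. Otherwise it equals $\{ju^\perp:|j|\le N\}$ with $N\ge1$. Since $\Gamma$ contains a point $\zeta$ with $u\cdot\zeta\ge\max(\|u\|_\nu,\|u\|_{\nu'})$, we then have $|\Gamma|\ge N\max(\|u\|_\nu,\|u\|_{\nu'})$.\qed

\medskip
\noindent{\bf Proof of Proposition \ref{cells}.} Take $V\min(1,\Pi_1(V))$ free cells of level $V$. Let $\rho_\nu=\max\{|\zeta|:\zeta\in M_\nu^*\}$. By \eqref{cs} and symmetry it suffices to fix $\nu$ and prove
$$\sum_{\nu':\,\rho_{\nu'}\le\rho_\nu}O_{\nu\nu'}\lc1/V .$$
There are at most $V$ terms. So we need only consider those in the second case of Lemma \ref{overlap} with $d_u(y_\nu),d_u(y_{\nu'})\ge m_0$.

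{\it All these terms have the same $u$.} Indeed $|u|\lc\rho_\nu$, since $u^\perp\in\Gamma$. Choose $\zeta\in M_\nu^*$ with $|\zeta|=\rho_\nu$. Two such vectors $u,u'$ satisfy
$$|\det(u,u')|\,\rho_\nu\le|u||u'\cdot\zeta|+|u'||u\cdot\zeta|\lc\rho_\nu/m_0 ,$$
so their determinant is zero.

Let $m\le d_u(y_\nu)<2m$ and $m'\le d_u(y_{\nu'})<2m'$. As $Q_{\nu'}$ is free, $V>V(u,m')$. Comparing areas in \eqref{count}, we see that each $m'$ occurs for $O(V/m')$ cells. The terms with $m'\ge cm$ therefore total $\lc\sum_{m'\ge cm}(V/m')\,mV^{-2}\lc1/V$.

Finally let $m'<cm$, with $c$ small, and $O_{\nu\nu'}\ne0$. Then some $\xi\in E_{\nu'}$ has $|u\cdot\xi|\le C/m\le r\|u\|_{\nu'}$. Hence some $\xi'\in\xi_{\nu'}+2rM_{\nu'}^*$ is orthogonal to $u$. By \eqref{r} and Lemma \ref{geom}, $Q_{\nu'}$ lies in a cap of area $O(V)$ cut off by a line parallel to $u$. These caps form two nested families, so there are $O(1)$ such $\nu'$. Each contributes at most $|E_\nu|\lc1/V$, since the translates $E_{\nu'}+k$ are disjoint.\qed

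\section{Two lemmas on exponential sums}

In this section $W$ is a large integer and blocks have length $W$. The function $\varphi$ is concave on an open interval containing the closures of all blocks considered, and $\kappa=-\varphi''$ as a measure. For a union of blocks $U$ let
$$F_U(\sigma,\theta)=\sum_{j\in U\cap\Z}e(\sigma\varphi(j)+j\theta).$$
Norms and measures refer to $(\sigma,\theta)\in[1,2]\times\T$. The first lemma uses the biorthogonality argument of Fefferman and C\'ordoba (\cite{Co}; see \cite{SZ} for rough convex curves).

\begin{lem}\label{bent}
If $U$ consists of $N$ blocks, each of $\kappa$-mass at least $1/W$, then $\|F_U\|_4^4\lc N^2W^2+NW^3$.
\end{lem}

\pf Splitting into three subfamilies, we may assume that any two blocks of $U$ have two other blocks of mass at least $1/W$ between them. Choose a Schwartz function $\beta\ge0$ with $\beta\ge1$ on $[1,2]$ and $\beta(0)=0$, such that $\check\beta(\lambda)=\int\beta(\sigma)e(\lambda\sigma)d\sigma$ is supported in $(-1,1)$.

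If $j_1\le j_3\le j_4\le j_2$ and $a=j_3-j_1=j_2-j_4$, then
$$\varphi(j_3)+\varphi(j_4)-\varphi(j_1)-\varphi(j_2)=\int_{j_1}^{j_2}\min(z-j_1,a,j_2-z)\,d\kappa(z).$$
This is at least $1$ unless $j_1,j_3$ lie in one block and $j_4,j_2$ lie in one block. Hence, summing over pairs of blocks,
$$\|F_U\|_4^4\le2\sum_{b,b'}T_{bb'},\qquad T_{bb'}=\int_\R\int_\T\beta(\sigma)|F_b|^2|F_{b'}|^2\,d\theta\,d\sigma .$$
Trivially $T_{bb}\lc W^3$.

Let $b$ precede $b'$. Let $\Delta\ge1/W$ be the mass between them, and $q=\kappa(b)+\kappa(b')$. Then
$$T_{bb'}=\sum_{n\in b,\,n'\in b'}\sum_a\check\beta(\lambda_a),\qquad\lambda_a=\varphi(n+a)-\varphi(n)-\varphi(n'+a)+\varphi(n'),$$
where $n+a\in b$ and $n'+a\in b'$. Here $\lambda_0=0$ and $\Delta\le\lambda_{a+1}-\lambda_a\le\Delta+q$. So the inner sum is always $O(1+1/\Delta)$.

Suppose $q\le\Delta\le1$. If $n,n'$ are farther than $1+1/\Delta$ from the ends of their blocks, compare the inner sum with a Riemann sum for $\Delta^{-1}\int\check\beta=0$. This shows that it is $O(1+q/\Delta^2)$. The other $O(W/\Delta)$ pairs contribute $O(W/\Delta^2)=O(W^2q/\Delta^2)$. Thus in all cases
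\begin{align*}
W^{-2}T_{bb'}&\lc1+\min\Big(\frac1\Delta,\frac q{\Delta^2}\Big)\\
&\lc1+\Big(\frac1\Delta-\frac1{\Delta+\kappa(b)}\Big)+\Big(\frac1\Delta-\frac1{\Delta+\kappa(b')}\Big).
\end{align*}
For fixed $b$ the intervals $[\Delta,\Delta+\kappa(b')]$ are disjoint, so the last bracket sums over $b'$ to at most $W$. The other bracket is summed over $b$ in the same way.\qed

\begin{lem}\label{flat}
Let $U$ have $N$ connected components, and suppose that $\gamma=\kappa(U)+N/W$ is less than $1/10$. Then, off a set of measure $O(\gamma)$, $F_U$ agrees with a function $H$ satisfying $\|H\|_2^2\lc\gamma W^2$.
\end{lem}

\pf Fix $\sigma$. On a component $U_l$ the numbers $\sigma(\varphi(j)-\varphi(j+1))$ are monotone and lie in an interval $J_l$ of length at most $2\kappa(U_l)$. The Kusmin--Landau inequality gives $|F_{U_l}|\lc1/\dist(\theta,J_l+\Z)$.

Let $\psi_l$ be a smooth cutoff on $\T$, equal to $1$ within $1/W$ of $J_l$ and supported within $2/W$ of $J_l$, with $\|\psi_l'''\|_1\lc W^2$. Put $H_l=(1-\psi_l)F_{U_l}$ and $H=\sum H_l$. Then $H=F_U$ off a set of measure $O(\gamma)$, and $\|H_l\|_{L^2(\T)}^2\lc W$.

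Since $|\widehat{\psi_l}(k)|\lc W^2|k|^{-3}$, we have
$$|\widehat{H_l}(j)|\lc(W/\dist(j,U_l))^2\quad\text{if }\dist(j,U_l)\ge W/2 .$$
The components are $W$-separated. So the sum over $l$ of these tails is $O(1)$ in $\ell^\infty$ and $O(NW)$ in $\ell^1$, and the remaining parts of the $\widehat{H_l}$ have disjoint supports. Hence $\|H\|_2^2\lc NW\le\gamma W^2$.\qed

\section{Lower bounds on strips -- the proof of Proposition \ref{strips}}

After a unimodular change of variables, $u=(1,0)$ and
$$K=\{(s,z):z\in I,\ g(z)<s<f(z)\},\qquad|I|\ge4 .$$
The functions $f$, $-g$ and $\ell=f-g$ are concave. Put $W=V/m\ge C_1$. The set $Z=Z(u,m,V)$ meets at least $W/C_1$ blocks. We shall choose in turn $B=B(\eps)$ large, $\delta=\delta(B)$ small, and $W_1=W_1(B,\delta)$ large.

We first show that
\begin{equation}\label{turn}
-\ell''([z-5W,z+5W])\ge\frac m{20W}\quad\text{if }z\in Z,\ \dist(z,\partial I)>10W .
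\end{equation}
Let $y=(s,z)$ satisfy $d_u(y)\ge m/2$ and $v(y)\le4V$. Then $\|u^\perp\|_y^*\le4W$ by \eqref{height}. Write $s=\lambda f(z)+(1-\lambda)g(z)$, and follow the line through $y$ with slope $ds/dz=\lambda f'(z)+(1-\lambda)g'(z)$, using right derivatives.

The tangent to $\ell$ at $z$ is nonnegative on $I$, so $5W|\ell'(z)|\le\ell(z)/2$. If \eqref{turn} fails, then at the heights $z\pm5W$ the function $f$ exceeds our line by more than $(1-\lambda)\ell(z)/2-m/4\ge0$. Likewise the line exceeds $g$ there. So $\|u^\perp\|_y^*\ge5W$, a contradiction.

\medskip
\noindent{\bf Case 1: $W\le W_1$.} Take $z\in Z$, so that $\ell(z)\ge m$. If $\dist(z,\partial I)>10W$, then \eqref{turn} gives either $\ell'\ge m/(40W)$ to the left of $z-5W$, or $\ell'\le-m/(40W)$ to the right of $z+5W$. In every case $\ell\ge m/8$ at some point within $10W$ of an endpoint of $I$, say the left one. By concavity some integer row $j_0$ within $11W$ of that endpoint has length at least $m/16$. It contains $n_0\ge m/32$ lattice points.

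Let $1/m\le t\le2/m$, and write $D(t,\theta)=\sum_{j\ge j_1}a_j(t)e(j\theta)$, where $j_1$ is the least integer in $I$. Then $|a_j(t)|\le m/2$ for all $j$. Also $|a_{j_0}(t)|=|\sin(\pi n_0t)/\sin(\pi t)|\gc m$ on a set of $t$ of measure $\gc1/m$.

For these $t$ let $p(w)=\sum_ja_j(t)w^{j-j_1}$. On $|w|=1/2$ we have $|p|\le m$, and the mean of $|p|$ is at least $2^{-11W}|a_{j_0}|$. So $\log^+(C_\eps|p|/V)$ has mean $\gc_\eps1$ on this circle. By subharmonicity the same holds on $|w|=1$. Integration in $t$ proves the proposition in this case.

\medskip
From now on $W>W_1$. Put $m'=Bm$, and let $I'$ be the interval $\{\ell\ge m'\}$. For each of the functions $\varphi=f/m'$ and $\varphi=-g/m'$ separately, we classify the blocks meeting $I$, using $\kappa=-\varphi''$. A block is
\begin{itemize}
\item {\it flat} if its closure lies in $I$ and its mass is less than $1/W$;
\item {\it bent} if its closure lies in $I'$ and its mass is at least $1/W$;
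\item {\it exceptional} otherwise.
\end{itemize}
If $z\notin I'$ and $\dist(z,\partial I)\ge W$, then $|\ell'(z)|\le\ell(z)/W\le m'/W$. So there are $O(1)$ exceptional blocks, and the flat blocks whose closures are not in $I'$ have total mass $O(1/W)$. Let $\gamma_f$ and $\gamma_g$ be the values of $\gamma$ in Lemma \ref{flat} for the two unions of flat blocks.

\medskip
\noindent{\bf Case 2: $\max(\gamma_f,\gamma_g)\ge\delta$.} By symmetry assume $\gamma_f\ge\delta$. For each flat block $[z_1,z_2)$ with closure in $I'$, take the interval of slopes $[f'_-(z_2),f'_-(z_1)]$. If the next block is bent, extend this interval downwards by $m'/W$. These intervals have disjoint interiors, so their union $\mathcal A$ satisfies
$$|\mathcal A|\ge m'(\gamma_f-C/W)\ge\delta m'/2 .$$

Let $\xi=t(1,-\alpha)$ with $1/m\le t\le2/m$ and $\alpha\in\mathcal A$. Such $\xi$ fill a set $X$ of area $\gc\delta/m$. The concave function $t(f(z)-\alpha z)$ is maximal at some $z^*\in I'$. Its derivative is at most $4B/W$ in modulus on the convex hull of $z^*$ and the flat block in question. So it is within $1/2$ of its maximum on a subinterval of $I'$ of length $W/(8B)$.

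For $z$ in that subinterval, the cap $\cC(\xi,1)$ contains the segment $f(z)-m/4<s<f(z)$. By Lemma \ref{geom}, every cell meeting $Y(X)$ therefore satisfies
$$v_\nu\gc V/B,\qquad d_u(y_\nu)\approx m .$$
The upper bound for $d_u$ comes from $u\cdot\xi\ge1/m$ and $\|\xi\|_\nu^*\lc1$.

These cells are fat. Indeed $\|u^\perp\|_\nu^*\gc W/B$ by \eqref{height}, and $\|k\|_\nu^*\ge d_u(y_\nu)\gc m_0$ for integer $k$ with $u\cdot k\ne0$. By \eqref{dual} we can select finitely many of them with $\delta/m\lc\sum1/v_\nu\lc1/m$.

For any two selected cells, $|u\cdot k|<1$ on $\Gamma$. So Lemma \ref{overlap} gives $O_{\nu\nu'}\lc m/(v_\nu v_{\nu'})$, and the hypothesis of \eqref{cs} holds. The dual cells lie in $\{|u\cdot\xi|\le C/m\}$, and the proposition follows.

\medskip
\noindent{\bf Case 3: $\gamma_f,\gamma_g<\delta$.} Let $N$ be the number of blocks that are bent for $f$ or for $g$. Consider a block meeting $Z$. By \eqref{turn}, either a bent or exceptional block lies within distance $11W$ of it, or the flat blocks within that distance have total mass at least $1/(20BW)$. Thus $W\lc N+1+\delta BW$, and our choice of $\delta$ and $W_1$ gives $N\gc W$.

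Let $t=\sigma/m'$ with $1\le\sigma\le2$. Then
\begin{equation}\label{rows}
2\pi it\,D^\flat(t,\theta)=\sum_{j\in I}e(tf(j)+j\theta)-\sum_{j\in I}e(tg(j)+j\theta).
\end{equation}
Let $\Phi$ be the result of keeping, in each sum, only the blocks bent for that function. Lemma \ref{bent} gives $\|\Phi\|_4^4\lc N^2W^2$.

A row that occurs in only one of the sums contributes $1$ to $\|\Phi\|_2^2$. A row that occurs in both contributes $\int_1^2|e(\sigma\ell(j)/m')-1|^2d\sigma\ge1$, because $\ell(j)\ge m'$. So $\|\Phi\|_2^2\ge NW$. By the Paley--Zygmund inequality, $|\Phi|\ge c_1W$ on a subset of $[1,2]\times\T$ of measure at least $c_1$, where $c_1>0$ is absolute.

The exceptional blocks contribute $O(W^{1/2})$ in $L^2$ to \eqref{rows}. Apply Lemma \ref{flat} to the flat blocks and \eqref{alias} to $D-D^\flat$. By Chebyshev's inequality, $|2\pi itD-\Phi|\le c_1W/2$ outside a set of measure
$$\lc\delta+\frac1W+\frac\Lambda{m'W}\le\delta+\frac1{W_1}+\frac1{\eps B}.$$
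The parameters can be chosen to make this measure less than $c_1/2$. Then $|D|\gc m'W\ge V$ on a subset of $T_{u,m}$ of measure $\gc1/m'$. This completes the proof of Proposition \ref{strips}, and of Theorem \ref{main}.\qed

\section{On the role of the lattice -- the proof of Theorem \ref{examples}}

(i) Here $\mu(\xi)\approx ab(1+a|\xi_1|+b|\xi_2|)^{-3/2}$. For $x\in[-\frac12,\frac12]^2$, summing first over $k_2$ gives
$$\sum_{k\ne0}\mu(x+k)^2\approx b\,(b/a+|x_1|)^{-2}.$$
The square root has integral $\approx b^{1/2}\log(2a/b)$. The term $k=0$ has integral $O(b^{1/2})$. Now apply Theorem \ref{main}.

\smallskip
(ii) Let $\Omega$ be the closed convex hull of the points $(\pm1/j,1/j^2)$, $j\ge1$. A convex $n$-gon of diameter $O(R)$ has Lebesgue constant $O(n\log^2R)$ (\cite{YY}, \cite{KL}). The part of $R\Omega$ at height at least $R^{1/2}$ is such a polygon, with $n\lc R^{1/4}$.

The rest of $R\Omega$ has $O(R^{1/2})$ rows. By Parseval's identity in $x_2$ it contributes at most
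$$CR^{1/4}\int_0^{1/2}\min(R,1/x_1)\,dx_1\lc R^{1/4}\log R .$$
This proves the upper bound.

Next let $N=R^{2/7}$, and consider the rectangle
$$X=[cN^{-1/2},2cN^{-1/2}]\times[-2cN^{1/2},-cN^{1/2}].$$
For $\xi\in X$ the function $y\cdot\xi$ is maximal on $R\Omega$ at a vertex with index $j\approx N$. At the two adjacent vertices it is smaller by $O(N^{1/2}RN^{-4})=O(1)$. These three vertices span a triangle of area $\approx R^2N^{-6}=N$. By \eqref{doubling}, $\mu_{R\Omega}\gc N$ on $X$.

Let $\Omega'$ be the rotated copy whose axis of symmetry has slope $\sqrt2$. Every nonzero $k\in\Z^2$ has distance $\gc1/|k|$ from this axis. For small $c$ the rotated rectangle, which has area $c^2$, therefore injects into $\T^2$. Theorem \ref{main} gives $L(R\Omega')\gc N=R^{2/7}$.\qed

\begin{thebibliography}{99}
\bibitem{Ba} K. I. Babenko, {\it On the mean convergence of multiple Fourier series and the asymptotics of the Dirichlet kernel of spherical means}, preprint (1971); Eurasian Math. J. 9 (2018), no. 4, 22--60.
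\bibitem{BL} I. B\'ar\'any and D. G. Larman, {\it Convex bodies, economic cap coverings, random polytopes}, Mathematika 35 (1988).
\bibitem{Be} E. S. Belinskii, {\it Behavior of Lebesgue constants in certain methods of summation of multiple Fourier series}, in: Metric Questions of the Theory of Functions and Mappings, Kiev, 1977.
\bibitem{BNW} J. Bruna, A. Nagel and S. Wainger, {\it Convex hypersurfaces and Fourier transforms}, Ann. of Math. 127 (1988).
\bibitem{BE} S. Bubeck and R. Eldan, {\it The entropic barrier: exponential families, log-concave geometry, and self-concordance}, Math. Oper. Res. 44 (2019).
\bibitem{Co} A. C\'ordoba, {\it The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.
\bibitem{Ke} D. G. Kendall, {\it On the number of lattice points inside a random oval}, Quart. J. Math. 19 (1948).
\bibitem{KL} Yu. Kolomoitsev and T. Lomako, {\it On the growth of Lebesgue constants for convex polyhedra}, Trans. Amer. Math. Soc. 370 (2018), 6909--6932.
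\bibitem{Li} E. Liflyand, {\it Lebesgue constants of multiple Fourier series}, Online J. Anal. Comb. 1 (2006).
\bibitem{LV} L. Lov\'asz and S. Vempala, {\it The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms 30 (2007).
\bibitem{P1} A. N. Podkorytov, {\it Intermediate rates of growth of Lebesgue constants in the two-dimensional case}, J. Soviet Math. 36 (1987).
\bibitem{P2} A. N. Podkorytov, {\it The asymptotic of a Fourier transform on a convex curve}, Vestnik Leningrad Univ. Math. 24 (1991).
\bibitem{SZ} A. Seeger and S. Ziesler, {\it Riesz means associated with convex domains in the plane}, Math. Z. 236 (2001).
\bibitem{YY} A. A. Yudin and V. A. Yudin, {\it Polygonal Dirichlet kernels and growth of Lebesgue constants}, Mat. Zametki 37 (1985).
\bibitem{Y} V. A. Yudin, {\it Behavior of Lebesgue constants}, Mat. Zametki 17 (1975).
\end{thebibliography}
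\end{document}
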